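\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\theoremstyle{definition}
\newtheorem*{deft}{Definition}
\newtheorem*{notat}{Notations}
\newtheorem{rque}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\ep}{\epsilon}
\newcommand{\la}{\lambda}
\newcommand{\cT}{\mathcal T}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cR}{\mathcal R}
\newcommand{\fg}{\mathfrak g}
\newcommand{\jc}{\langle c\rangle}

\title{On the three-dimensional finite Larmor radius approximation for electrons: the kinetic limit in Sobolev regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

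\begin{document}
\maketitle

\begin{abstract}
We study the Vlasov--Poisson system for electrons in a fixed background of ions, in the three-dimensional finite Larmor radius scaling. Han-Kwan justified the limit for analytic solutions of a fluid model, formally derived from this system. We justify it for the kinetic system itself, with data of finite Sobolev regularity which may be large, inhomogeneous and ill-prepared. The only structural assumption is a condition of Penrose type on the average of the datum over the perpendicular variables. For non-degenerate profiles, we show that this condition is equivalent to the spectral stability of the average at all times close to zero. As special cases we obtain, under the same condition, the one-dimensional quasineutral limit for electrons and local existence and uniqueness for the one-dimensional kinetic incompressible Euler equation.
\end{abstract}

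\textbf{Keywords}: Finite Larmor radius approximation -- Quasineutral limit -- Penrose condition -- Plasma oscillations -- Uniform Sobolev estimates.

\section{Introduction}

\subsection{Presentation of the problem}

We consider electrons in a strong constant magnetic field, in a regime where the plasma is quasineutral along the field lines.

\begin{notat}
The position is $(x_\perp,z)\in\T^2\times\T$ and the velocity is $(v_\perp,v)\in\R^2\times\R$, where $z$ and $v$ are the components along the magnetic field. For $w\in\R^2$ we set $w^\perp=(w_2,-w_1)$, and $\cR_\tau$ is the rotation defined by $\cR_0=I$, $\p_\tau\cR_\tau w=(\cR_\tau w)^\perp$. We write $\langle v\rangle=(1+|v|^2)^{1/2}$.
\end{notat}

The scaled system, taken from \cite{HK}, is
\begin{equation}\label{VP}
\left\{\begin{aligned}
&\p_tf_\ep+\frac{v_\perp}{\ep}\cdot\nabla_{x_\perp}f_\ep+v\,\p_zf_\ep
+\Big(\frac{v_\perp^\perp}{\ep}-\nabla_{x_\perp}V_\ep\Big)\cdot\nabla_{v_\perp}f_\ep-\ep\,\p_zV_\ep\,\p_vf_\ep=0,\\
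&-\ep^2\p_z^2V_\ep-\Delta_{x_\perp}V_\ep=\int f_\ep\,dv_\perp dv-1,
\end{aligned}\right.
\end{equation}
with a probability density $f_{\ep,0}$ as initial datum. We define the \emph{parallel profile}, its moments and the averaged parallel field by
\[
\cF_\ep=\int f_\ep\,dx_\perp dv_\perp,\qquad
(\rho_\ep,j_\ep,\Pi_\ep)=\int(1,v,v^2)\cF_\ep\,dv,\qquad
E_\ep=-\ep\,\p_z\int V_\ep\,dx_\perp .
\]
When $f_\ep$ does not depend on $x_\perp$, they solve
\begin{equation}\label{VP1}
\p_t\cF_\ep+v\,\p_z\cF_\ep+E_\ep\p_v\cF_\ep=0,\qquad \ep\,\p_zE_\ep=\rho_\ep-1 .
\end{equation}
The limit $\ep\to0$ in \eqref{VP} therefore contains the one-dimensional quasineutral limit for electrons.

The scaling is due to Fr\'enod and Sonnendr\"ucker \cite{FS}, who treated the two-dimensional problem; see also \cite{BFH}. The three-dimensional problem for ions was solved in \cite{HK0}. For electrons, Han-Kwan \cite{HK} formally reduced \eqref{VP} to a fluid system by a monokinetic ansatz. His Theorems 2.1 and 2.2 give a uniform life span and the convergence for that fluid system, with analytic data. The limit of \eqref{VP} itself was left open. It was also argued there that, because of the perpendicular variables, stability of the velocity profiles would not suffice.

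Even without magnetic field, the quasineutral limit for electrons has been justified only for special classes of data (see the survey \cite{Ia}):
\begin{itemize}
\item analytic data \cite{Gr96} and exponentially small perturbations of them \cite{HI,Ia};
\item asymptotically monokinetic data \cite{Br,Mas};
\item in dimension one, data close to a homogeneous symmetric profile with one bump \cite{HH}. An argument for inhomogeneous one-bump data was sketched by Grenier \cite{Gr99}.
\end{itemize}
The limit fails near Penrose unstable profiles \cite{Gr99,HH,BEH}. General Penrose stable Sobolev data were treated by Han-Kwan and Rousset \cite{HR} for \emph{ions}. They left aside the case of electrons, where the loss of derivatives is combined with fast plasma oscillations.

We prove the limit for \eqref{VP} in Sobolev spaces, under a stability condition on the parallel profile alone. The limit $g(t,x,w,z,c)$ depends on the guiding center $x\in\T^2$ and on filtered velocities $(w,c)\in\R^2\times\R$. It solves
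\begin{equation}\label{lim}
\left\{\begin{aligned}
&\p_tg+c\,\p_zg-\p_zp(t,z)\,\p_cg-\nabla_x^\perp\Psi\cdot\nabla_xg+\nabla_w^\perp\Psi\cdot\nabla_wg=0,\qquad \int g\,dx\,dw\,dc=1,\\
&\Psi=\sum_{k\in\mathbb Z^2\setminus\{0\}}\frac{e^{2\pi ik\cdot x}}{4\pi^2|k|^2}\int J_0(2\pi|k||w-w'|)\,\hat g(t,k,w',z,c)\,dw'dc .
\end{aligned}\right.
\end{equation}
Here $\hat g$ is the Fourier transform in $x$ and $J_0$ is the Bessel function. The potential $\Psi$ is the periodic version of the effective potential of \cite{BFH}. The pressure $p$ enforces the ``incompressibility in average'' predicted in \cite{HK}.

The main difficulty can be read on the dispersion relation of \eqref{VP1} around a profile $\cF(v)$. For the wave number $k$ and the phase velocity $\omega$, it is
\begin{equation}\label{chi}
\ep k^2+\chi(\omega)=0,\qquad \chi(\omega)=-\int\frac{\cF'(v)}{v-\omega}\,dv,\qquad \operatorname{Im}\omega>0 .
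\end{equation}
Since $\chi\sim-\omega^{-2}$ at infinity, this symbol is not bounded away from zero, even for a Maxwellian. The ellipticity used in \cite{HR} is thus not available. We construct instead a holomorphic multiplier $\mathsf N(\omega)$ such that $\operatorname{Im}\big(\mathsf N\,(\ep k^2+\chi)\big)\ge0$ for all $k$ at once. We then turn this sign into an estimate for the nonlinear problem, by testing the equation against the solution of a backward transport equation.

Several ingredients come from earlier work. The filtering of the oscillations follows \cite{Gr96,HK}. For one-bump profiles $\mathsf N$ can be taken affine, and the estimate is then a weighted energy estimate of the kind proposed in \cite{Gr99}. Operators of the same form as our operator $\cL$ below were used by Teshukov \cite{Te} and Morrison \cite{Mo} to diagonalize the Benney and linearized Vlasov equations. Lemma \ref{aver} is a dual averaging lemma in the spirit of \cite{GLPS,HR}.

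\subsection{Organization of the paper}

Section \ref{sec-res} contains the statements. The uniform estimates (Theorem \ref{exi}) are proved in Section \ref{sec-exi}, and the convergence (Theorem \ref{con}) in Section \ref{sec-con}. In Section \ref{sec-sharp} we compare our stability condition with spectral stability.

\section{Statement of the results}\label{sec-res}

For $k\in\mathbb N$ and $\sigma\in\R$, let $H^k_\sigma$ be the space of functions on $\T^3\times\R^3$ with finite norm
\[
\|h\|_{k,\sigma}=\Big(\sum_{|\alpha|\le k}\big\|\langle v_\perp\rangle^2e^{\sigma\langle v\rangle}\p^\alpha h\big\|_{L^2}^2\Big)^{1/2}.
\]
We use the same notation when the velocity is called $(w,c)$. We also use it for functions on $\T\times\R$, with the factor $\langle v_\perp\rangle^2$ omitted.

Fix an integer $s\ge8$ and $\sigma_0>0$, and set $\sigma_1=\sigma_0/4$, $\sigma_2=\sigma_0/8$. We assume
\begin{equation}\tag{H}
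\sup_\ep\Big(\|f_{\ep,0}\|_{s+1,\sigma_0}+\|\sqrt\ep\,E_\ep(0)\|_{H^s}\Big)<\infty,\qquad f_{\ep,0}\to f_0\ \text{ in }L^2 .
\end{equation}
The bound on the field means $\|\rho_\ep(0)-1\|_{H^{s-1}}\le C\sqrt\ep$, which is the size allowed in \cite{HK}. Let $\cF_{\ep,0}$ and $\cF_0$ be the parallel profiles of $f_{\ep,0}$ and $f_0$.

\begin{deft}
The data satisfy \emph{condition} (P) if there are a constant $\Lambda$ and disjoint open sets $\Omega_+,\Omega_-\subset\T\times\R$, with $\Omega_\pm$ containing all points where $\pm v$ is large enough, such that:
\begin{itemize}
\item[(P1)] there are functions $\cF^\sharp_\ep$ with $\|\cF_{\ep,0}-\cF^\sharp_\ep\|_{s+1,\sigma_0}\le\Lambda\ep$ and
\[
|\p_z\cF^\sharp_\ep|\le\mp\Lambda\,\p_v\cF^\sharp_\ep\quad\text{on }\Omega_\pm ;
\]
\item[(P2)] at each point $(z,v)\notin\Omega_+\cup\Omega_-$ where $\p_v\cF_0=0$,
\[
\int\frac{\cF_0(z,v')-\cF_0(z,v)}{(v'-v)^2}\,dv'<0 .
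\]
\end{itemize}
A single profile $\cF_0$ satisfies (P) if this holds with $\cF^\sharp_\ep=\cF_{\ep,0}=\cF_0$.
\end{deft}

Condition (P2) is the criterion of Penrose \cite{Pe}. Condition (P1) says that the tails are monotone, in a way that free transport does not immediately destroy.

\begin{thm}\label{exi}
Assume \textup{(H)} and \textup{(P)}. There exist $T,\ep_0>0$ such that, for $\ep\le\ep_0$, system \eqref{VP} has a unique solution $f_\ep\in C([0,T];H^{s+1}_{\sigma_0})$, and
\[
\sup_{\ep\le\ep_0}\ \sup_{t\le T}\Big(\|f_\ep\|_{s-1,\sigma_1}+\|\cF_\ep\|_{s,\sigma_1}+\|\sqrt\ep\,E_\ep\|_{H^s}\Big)<\infty .
\]
\end{thm}

\begin{thm}\label{con}
Assume moreover that $\sqrt\ep\,E_\ep(0)\to\cE_0$ in $L^2$. Set $j_0=\int v\cF_0\,dv$, $\bar j_0=\int j_0\,dz$ and
\[
A(t,z)=\big(\cE_0+i(j_0-\bar j_0)\big)(z-\bar j_0t).
\]
Then \eqref{lim} has a unique solution $g\in L^\infty(0,T;H^{s-1}_{\sigma_1})$ with initial datum
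\[
g(0,x,w,z,c)=f_0\big(x-w^\perp,\,z,\,w,\,c+j_0(z)-\bar j_0\big).
\]
As $\ep\to0$, uniformly on $[0,T]$,
\begin{gather*}
\sqrt\ep\,E_\ep-\operatorname{Re}\big(Ae^{it/\sqrt\ep}\big)\to0\quad\text{in }H^{s-1}(\T),\\
f_\ep\Big(t,\,x-(\cR_{t/\ep}w)^\perp,\,z,\,\cR_{t/\ep}w,\,c+\operatorname{Im}\big(Ae^{it/\sqrt\ep}\big)\Big)\to g\quad\text{in }H^{s-2}(\T^3\times\R^3).
\end{gather*}
\end{thm}

\begin{rque}\leavevmode
\begin{itemize}
\item Take $f_{\ep,0}=\cF_{\ep,0}(z,v)\mathcal M(v_\perp)$, with $\mathcal M$ a Maxwellian. We obtain the quasineutral limit for \eqref{VP1}. We also obtain local existence and uniqueness for the kinetic Euler equation $\p_tF+v\p_zF-\p_zp\,\p_vF=0$, $\int F\,dv=1$, for nonnegative data in $H^{s+1}_{\sigma_0}$ which have density $1$ and constant current and satisfy (P).
\item The profiles may have several bumps, or compact support. No symmetry or smallness is required.
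\item The cold data of \cite{HK} become admissible once they are heated. Let $\varrho_0>0$ and $v_0$ be smooth on $\T^3$, with $\int\varrho_0\,dx_\perp=1$, and take
\[
f_{\ep,0}=\varrho_0\,\mathcal M(v_\perp)\,(2\pi\mathsf T)^{-1/2}e^{-(v-v_0)^2/2\mathsf T},\qquad \mathsf T>\tfrac14\sup_z\big(\operatorname{osc}_{x_\perp}v_0\big)^2 .
\]
Then $\p_v^2\log\cF_0\le-\mathsf T^{-1}+(\operatorname{osc}_{x_\perp}v_0)^2/4\mathsf T^2<0$. The only critical point in $v$ is thus the maximum, which gives (P2). For large $|v|$ we have $|\p_z\cF_0|\le C|v|\cF_0\le-C'\operatorname{sgn}(v)\,\p_v\cF_0$, which gives (P1).
\end{itemize}
\end{rque}

\section{Proof of Theorem \ref{exi}}\label{sec-exi}

We drop the index $\ep$ and set $\la=\sqrt\ep$, $\cE=\la E$. We use the Hilbert transform in the parallel velocity, normalized as
\[
\cH h(v)=\mathrm{p.v.}\int\frac{h(v')}{v'-v}\,dv' .
\]
It is antisymmetric and bounded on $H^k(\T\times\R)$.

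\subsection{Construction of the multiplier}

Let $\Gamma_0=\p_v\cF_0$, and let $\mathcal K$ be the complement of $\Omega_+\cup\Omega_-$, which is compact.

\begin{lem}\label{mult}
There exist $v_*\in C^\infty(\T)$ and a nonnegative $n_0\in C_c^\infty(\T\times\R)$, positive on $\mathcal K$, with the following property. Set
\[
N_0=v-v_*+\cH n_0,\qquad m_0=-N_0\Gamma_0-n_0\cH\Gamma_0 .
\]
Then each point of $\T\times\R$ satisfies one of these conditions:
\begin{itemize}
\item[\textup{(a)}] $m_0>0$;
\item[\textup{(b)}] it lies in $\Omega_\pm\setminus\operatorname{supp}n_0$, and $\pm N_0>0$;
\item[\textup{(c)}] it lies in $\Omega_\pm$, $\pm N_0>0$, and $\cH\Gamma_0<0$.
\end{itemize}
\end{lem}

\begin{proof}
On the real axis, the function \eqref{chi} associated with $\cF_0(z,\cdot)$ is $\chi=-\cH\Gamma_0-i\pi\Gamma_0$. At a zero of $\Gamma_0$, the integral in (P2) equals $\cH\Gamma_0$. Hence $\mathcal K$ lies in the open set $\mathcal O=\{\chi\notin(-\infty,0]\}$, on which $\arg\chi\in(-\pi,\pi)$ is continuous.

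Take $\kappa\in C_c^\infty(\mathcal O;[0,1])$ equal to $1$ near $\mathcal K$. Approximating $(\pi-\arg\chi)/2$ uniformly, we find a smooth $\vartheta_0$ such that $\vartheta_0$ and $\vartheta_0+\arg\chi$ lie in $(0,\pi)$ on $\operatorname{supp}\kappa$. The function
\[
\vartheta=\kappa\vartheta_0+(1-\kappa)\pi\mathbf 1_{\Omega_-}
\]
is smooth. Passing to the limit in (P1) gives $\pm\arg\chi\ge0$ on $\Omega_\pm\cap\mathcal O$. By convexity, $\vartheta$ and $\vartheta+\arg\chi$ therefore lie in $(0,\pi)$ wherever $\kappa>0$.

For $\operatorname{Im}\omega>0$ and large $\ell$, set
\[
\mathsf N(z,\omega)=(\omega+\ell)\exp\Big(\frac1\pi\int_{-\ell}^\infty\frac{\vartheta(z,v)}{v-\omega}\,dv\Big).
\]
This does not depend on $\ell$, because $\vartheta=\pi$ for very negative $v$. So $\mathsf N$ extends smoothly and without zeros to the closed half-plane, and its argument on the real axis is $\vartheta$. At infinity $\mathsf N=\omega-v_*(z)+O(1/|\omega|)$, with $v_*$ real and smooth.

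Let $n_0=\pi^{-1}|\mathsf N|\sin\vartheta$ on the real axis, so that $\{n_0>0\}=\{\kappa>0\}$. The function $\mathsf N-\omega+v_*-\int n_0(v-\omega)^{-1}dv$ is real on the axis and tends to $0$ at infinity, so it vanishes. Thus, on the axis,
\[
\mathsf N=N_0+i\pi n_0,\qquad \pi m_0=\operatorname{Im}(\mathsf N\chi).
\]
If $\kappa>0$ at a point, this gives (a). If $\kappa=0$, the point lies in $\Omega_\pm$, with $n_0=0$ and $\pm N_0>0$. Either (b) holds, or the point lies in $\operatorname{supp}\kappa\subset\mathcal O$. In the latter case we get (a) if $\Gamma_0\ne0$, and (c) if $\Gamma_0=0$.
\end{proof}

\subsection{Filtering of the plasma oscillations}

For fixed $\ep$, the usual energy method gives a unique local solution of \eqref{VP} in $H^{s+1}_{\sigma_0}$. It persists as long as $\|f\|_{s-1,\sigma_1}$ stays bounded. Indeed, since $\nabla V$ gains one derivative over the density, one has $\frac d{dt}\|f\|_{k,\sigma_0}\le C_\ep(1+\|f\|_{k-1,\sigma_1})\|f\|_{k,\sigma_0}$ for $k=s,s+1$. We thus only need a priori estimates.

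Let $\phi=V-\int V\,dx_\perp$ and $\bar j=\int j\,dz$. The Poisson equation and the balance of mass and momentum give
\begin{equation}\label{mom}
\begin{gathered}
\la^2\p_zE=\rho-1,\qquad \la^2\p_tE=\bar j-j,\qquad \p_tj=E-q,\\
q=\p_z\big(\Pi-\tfrac12\cE^2\big)+\ep\int\p_z\phi\,f\,dx_\perp dv_\perp dv .
\end{gathered}
\end{equation}
Let $P_\la$ be the projection on the Fourier modes $0<|k|\le1/\la$ in $z$, and set
\[
u=P_\la j,\qquad \xi=P_\la\cE,\qquad K=E-\p_tu=(1-P_\la)E+P_\la q .
\]
Note that $u=-\la\p_t\xi$. With $y=(x,w)$, we define
\[
g(t,y,z,c)=f\big(t,x-(\cR_{t/\ep}w)^\perp,z,\cR_{t/\ep}w,c+u\big),\qquad
\tilde\phi(t,y,z)=\phi\big(t,x-(\cR_{t/\ep}w)^\perp,z\big).
\]
We write $\nabla=(\p_z,\p_c)$ and introduce the operators
\begin{gather*}
\cT=\p_t+B\cdot\nabla,\qquad B=(B_1,B_2)=\big(c+u,\ K-(c+u)\p_zu\big),\\
\cT'=\cT+a\cdot\nabla_y+b\,\p_c,\qquad a=\big(-\nabla_x^\perp\tilde\phi,\nabla_w^\perp\tilde\phi\big),\qquad b=-\ep\,\p_z\tilde\phi .
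\end{gather*}
Both vector fields are divergence free. With $F=\int g\,dy$, the Vlasov equation yields
\begin{equation}\label{eqg}
\cT'g=0,\qquad \cT F=S:=-\p_c\int bg\,dy .
\end{equation}

Let $\theta$ be a smooth even cut-off, nonincreasing on $\R_+$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. We call $(z,v)$, with $v=c+u(0,z)$, the \emph{label} of the trajectory of $\cT$ starting from $(z,c)$. Define $\bar F$, $n$, $\mu$ by $\cT\bar F=\cT n=\cT\mu=0$ and
\[
\bar F(0)=\theta(\la^{1/2}v)\,\cF^\sharp_\ep(z,v),\qquad n(0)=n_0(z,v),\qquad \mu(0)=|\nabla\bar F(0)|+n(0).
\]
Set $F^r=F-\bar F$, $\Gamma=\p_c\bar F$ and $e=\p_z^sE$. Let $\psi$ solve
\[
\cT\psi=e,\qquad \psi(0)=\p_z^su(0).
\]
We measure it with
\[
\|\psi\|_*^2=\iint\big(\jc\mu\,\psi^2+\la^2n\,|\nabla\psi|^2\big)\,dz\,dc .
\]

\paragraph{The bootstrap.}
The quantity
\[
\mathcal N(t)=\|g\|_{s-1,\sigma_1}+\|F\|_{s,\sigma_1}+\|j\|_{H^s}+\|\cE\|_{H^s}+\|\psi\|_*
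\]
is continuous in time. We assume that $\mathcal N\le M$ on $[0,T]$, with $M\ge1$, and we shall prove that
\begin{equation}\label{goal}
\mathcal N\le C_0M^{1/2}\quad\text{on }[0,T],
\end{equation}
provided $T$ and $\ep$ are small in terms of $M$.

Constants $C_0$ are independent of $M,T,\ep$, and constants $C_M$ are independent of $T,\ep$. Any quantity $C_M(T^{1/2}+\la^{1/2})$ may thus be taken as small as we like. Unless stated otherwise, $\sigma$ is an arbitrary number in $(0,\sigma_0)$. Constants may depend on it, and only finitely many values are used.

By (H), the norms $\|u(0)\|_{H^{s+1}}$, $\|g(0)\|_{s+1,\sigma_0}$ and $\mathcal N(0)$ are at most $C_0$. Since $\phi$ has no Fourier mode with $k_\perp=0$, we have, as in \cite{HK},
\begin{equation}\label{ell}
\|\phi\|_{H^k}+\|\nabla_{x_\perp}\phi\|_{H^k}+\|\ep\,\p_z\phi\|_{H^k}\le C_0\|g\|_{k,\sigma}.
\end{equation}
The derivatives of $a,b$ up to order $s-3$ are therefore bounded by $C_M$. Also $\|q\|_{H^{s-1}}\le C_M$ and $\la^2\|E\|_{H^{s+1}}\le C_M$. From the definition of $K$ and $u$ we deduce
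\begin{equation}\label{Ku}
\|K\|_{H^{s-1+l}}+\|u\|_{H^{s+l}}\le C_M\la^{-l},\qquad l=0,1,2 .
\end{equation}
Next, \eqref{mom} gives $\p_t\bar j=-\int q\,dz$ and
\begin{equation}\label{osc}
\p_tA_\ep=-ie^{-it/\la}\Big(q-\int q\,dz\Big),\qquad A_\ep:=e^{-it/\la}\big(\cE+i(j-\bar j)\big).
\end{equation}
It follows that
\begin{equation}\label{low}
\|j\|_{H^{s-1}}+\|u\|_{H^{s-1}}\le C_0 .
\end{equation}

The only unbounded entry of $\nabla B$ is $\p_zB_2$, which contains $-c\,\p_z^2u$. This term oscillates in time, and we remove it with the function $\eta=\la c\,\p_z^2\xi$. Since $u=-\la\p_t\xi$,
\[
\cT\eta-\p_zB_2=\la c(c+u)\p_z^3\xi+\la B_2\p_z^2\xi-\p_z(K-u\p_zu).
\]
On $\mathcal D=\{|c|\le5\la^{-1/2}\}$ we thus have
\begin{equation}\label{eta}
\la^{-1/2}\|\eta\|_{W^{1,\infty}(\mathcal D)}+\|\cT\eta-\p_zB_2\|_{W^{1,\infty}(\mathcal D)}+\|\eta\,\p_zB_2\|_{W^{1,\infty}(\mathcal D)}\le C_M .
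\end{equation}

\subsection{Transport estimates}

Let $\mathcal X$ be $\cT$ or $\cT'$, and let $\Phi_{t,\tau}$ be its flow from time $\tau$ to time $t$. The flow preserves the Lebesgue measure. Along a trajectory, $\jc$ and $\langle w\rangle$ vary by a factor at most $e^{C_MT}$.

\begin{lem}\label{transp}\leavevmode
\begin{itemize}
\item[\textup{(i)}] If a vector-valued $h$ satisfies $|\mathcal Xh|\le C_M\jc|h|+|R|$, then
\[
\|h(t)\|_{0,\sigma(t)}\le\|h(0)\|_{0,\sigma}+\int_0^t\|R(\tau)\|_{0,\sigma(\tau)}\,d\tau,
\]
where $\sigma(t)=\sigma-\nu t$ and $\nu$ is independent of $T$ and $\ep$.
\item[\textup{(ii)}] On the trajectories which meet $\{|c|\le4\la^{-1/2}\}$,
\[
|D\Phi_{t,\tau}-I|\le C_M(T+\la^{1/2}),\qquad |D^2\Phi_{t,\tau}|+|D^3\Phi_{t,\tau}|\le C_M\jc^2 .
\]
\end{itemize}
\end{lem}

\begin{proof}
(i) For large $\nu$, the weight $W=\langle w\rangle^2e^{\sigma(t)\jc}$ satisfies $\mathcal X(W|h|)\le W|R|$. We integrate along the flow.

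(ii) These trajectories stay in $\mathcal D$. Write the linearized flow in the unknowns $(\delta y,\delta z,\delta c-\eta\,\delta z)$. By \eqref{eta}, it is a linear system with coefficients bounded by $C_M$, and the change of unknowns is $I+O(C_M\la^{1/2})$. This gives the first bound. The second follows from Duhamel's formula, because the second and third derivatives of the vector field are $O(C_M\jc)$.
\end{proof}

As $T$ is small, the loss of weight in (i) is arbitrarily small. The next lemma gains a factor $\la^{1/2}$ over (i).

\begin{lem}\label{aver}
Let $-\sigma_0\le\sigma'<\sigma\le\sigma_0$ and $t_0\in[0,T]$. Assume that $\Theta$ and $\varphi=\varphi(t,z)$ satisfy, on $[0,T]$,
\[
\|\Theta\|_{3,\sigma}\le1,\qquad\|\varphi\|_{L^2}+\la\|\p_z\varphi\|_{L^2}\le1 .
\]
If $\mathcal Xh=\Theta\,\p_z\varphi$ and $h(t_0)=0$, then $\|h(t)\|_{0,\sigma'}\le C_M(T/\la)^{1/2}$ on $[0,T]$.
\end{lem}

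\begin{proof}
Let $Z_\tau$ be the $z$-component of $\Phi_{\tau,t_0}$, and $\Theta_\tau=\Theta(\tau)\circ\Phi_{\tau,t_0}$. Then
\[
h(t)\circ\Phi_{t,t_0}=\int_{t_0}^t\Theta_\tau\,\p_z\varphi(\tau,Z_\tau)\,d\tau .
\]
It suffices to bound this function in $H^0_{\sigma''}$, where $\sigma''=(\sigma+\sigma')/2$. Below we use that the flow preserves the measure and that $H^1(\T)\subset L^\infty(\T)$.

On $\{|c|\ge\la^{-1/2}\}$, the margin $\sigma-\sigma''$ gives the bound $C_0T\la^{-1}e^{-\la^{-1/2}/C_0}$. The square of the remaining norm is at most $\iint|I(\tau,\tau')|\,d\tau\,d\tau'$, where
\[
I=\int W\,\Theta_\tau\Theta_{\tau'}\,\p_z\varphi(\tau,Z_\tau)\,\p_z\varphi(\tau',Z_{\tau'}),\qquad W=\theta(\la^{1/2}c)\,\langle w\rangle^4e^{2\sigma''\jc}.
\]
The Cauchy--Schwarz inequality gives $|I|\le C_M\la^{-2}$.

For a second bound, let $\{h_1,h_2\}=\p_zh_1\p_ch_2-\p_ch_1\p_zh_2$. By Lemma \ref{transp}(ii), on the support of $W$,
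\[
\Delta:=\{Z_\tau,Z_{\tau'}\}=\int_\tau^{\tau'}\{Z_\tau,B_1(\tau'')\circ\Phi_{\tau'',t_0}\}\,d\tau''=(\tau'-\tau)\Delta_0 ,
\]
where $\Delta_0\ge1/2$ and the derivatives of $\Delta_0$ up to order two are $O(C_M\jc^2)$. The vector fields $L=\Delta^{-1}\{\cdot,Z_{\tau'}\}$ and $L'=\Delta^{-1}\{Z_\tau,\cdot\}$ satisfy
\[
\p_z\varphi(\tau,Z_\tau)\,\p_z\varphi(\tau',Z_{\tau'})=LL'\big[\varphi(\tau,Z_\tau)\,\varphi(\tau',Z_{\tau'})\big].
\]
We integrate by parts twice and apply the Cauchy--Schwarz inequality. At most two derivatives fall on $\Theta$, and the powers of $\jc$ are absorbed by the margin in the weight. Hence $|I|\le C_M|\tau-\tau'|^{-2}$. To conclude, note that
\[
\int_0^T\!\!\int_0^T\min\big(\la^{-2},|\tau-\tau'|^{-2}\big)\,d\tau\,d\tau'\le4T/\la .\qedhere
\]
\end{proof}

\subsection{A priori estimates}

\subsubsection{Estimates on $g$ and $F^r$}

The following lemma shows that the perpendicular dynamics has a small effect on the parallel profile.

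\begin{lem}\label{crude}
We have
\begin{gather}
\|g\|_{s-1,\sigma}+\la\|g\|_{s,\sigma}+\la^{3/2}\|g\|_{s+1,\sigma}\le C_0,\label{estg}\\
\|F^r\|_{s-2,\sigma}\le C_0\la^2,\qquad\|F^r\|_{s,\sigma}\le C_0\la^{1/2},\qquad\|\cT\p_z^sF^r\|_{0,\sigma}\le C_M\la^{1/2}.\label{estr}
\end{gather}
\end{lem}

\begin{proof}
Let $s-2\le k\le s+1$ and $h=(\p^\alpha g)_{|\alpha|\le k}$. By Leibniz' formula, $|\cT'h|\le C_M\jc|h|+|R|$, where $R$ collects the terms of two kinds:
\begin{itemize}
\item[(1)] $\p^\gamma(a,b)\cdot\nabla_{y,c}\p^{\alpha-\gamma}g$ with $|\gamma|\ge s-2$;
\item[(2)] $\p^\gamma B\cdot\nabla\p^{\alpha-\gamma}g$ with $|\gamma|\ge s-1$.
\end{itemize}
In each of them we put the coefficient in $L^2_{x,z}$, uniformly in $w$, and the other factor in weighted $L^2_{w,c}L^\infty_{x,z}$. This costs two derivatives of $g$.

For $k=s-2$ only (1) occurs, and $\|R\|_{0,\sigma(t)}\le C_M\|g\|_{3,\sigma(t)}$. Lemma \ref{transp}(i) and Gronwall's lemma give $\|g\|_{s-2,\sigma}\le C_0$.

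For $k\ge s-1$, the factor containing $g$ has order at most $4$. It is controlled by the previous bound, since $s-2\ge6$. By \eqref{ell} and \eqref{Ku}, the terms (1) are bounded by $C_0\|g\|_{k,\sigma(t)}$ and the terms (2) by $C_M\la^{s-1-k}$. This proves the bounds for $k=s-1$ and $k=s$.

For $k=s+1$, the terms (2) are $O(C_M\la^{-1})$, except for the source
\[
-\big(\p_z^{s+1}K-(c+u)\p_z^{s+2}u\big)\p_cg
\]
in the equation for $\p_z^{s+1}g$. Let $h_0$ solve the equation $\cT'h_0=$ this source, with $h_0(0)=0$. Lemma \ref{aver}, applied with $\varphi$ proportional to $\la\p_z^sK$ and to $\la\p_z^{s+1}u$, gives $\|h_0\|_{0,\sigma}\le C_MT^{1/2}\la^{-3/2}$. We now replace the component $\p_z^{s+1}g$ of $h$ by $\p_z^{s+1}g-h_0$. This removes the exceptional source and creates new ones of size $C_M\la^{-3/2}$. The same argument as before then gives \eqref{estg}.

By \eqref{ell}, $\|\ep\,\p_z\phi\|_{H^k}\le C_0\la^2\|g\|_{k+1,\sigma}$. The same product estimates give
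\[
\|S\|_{k,\sigma}\le C_0\la^2\|g\|_{s-1,\sigma}\|g\|_{k+1,\sigma},\qquad s-2\le k\le s .
\]
So $\|S\|_{s-2,\sigma}\le C_0\la^2$ and $\|S\|_{s,\sigma}\le C_0\la^{1/2}$. We have $\cT F^r=S$. Moreover $\|F^r(0)\|_{s+1,\sigma}\le C_0\la^2$, by (P1) and the exponential decay of the data. Lemma \ref{transp}(i) gives the first bound in \eqref{estr}. At order $s$, the terms of kind (2) for $F^r$ are then at most $C_M\la^{-1}\la^2$, and the other two bounds follow.
\end{proof}

\subsubsection{Propagation of the stability condition}

From now on $\Phi$ is the flow of $\cT$. Set $c_*(z)=v_*(z)-u(0,z)$ and
\[
N=c-c_*+\cH n,\qquad \cL h=Nh+n\,\cH h,\qquad m=-\cL\Gamma .
\]
The transform $\cH$ commutes with $\p_c$ and $c\,\p_c$, and $\cH(ch)=c\,\cH h+\int h\,dc$. Hence
\[
\cT\cH h=\cH\cT h-\p_z\int h\,dc .
\]
Using $\cT n=0$ and the antisymmetry of $\cH$, we obtain the two identities on which the proof rests:
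\begin{equation}\label{alg}
\cT\cL h=\cL\cT h+(\cT N)h-n\,\p_z\!\int h\,dc,\qquad \int\cL h\,dc=\int(c-c_*)h\,dc .
\end{equation}
The function $n$ is supported in $\{|c|\le C_0\}$ and bounded in $C^3$, and $\cT N=B_2-B_1\p_zc_*-\p_z\int n\,dc$. So $N$, $\cT N$ and their gradients are $O(C_M\jc)$. We also note that
\begin{equation}\label{TG}
\cT\Gamma=\p_zu\,\Gamma-\p_z\bar F,\qquad \cT\cH\Gamma=\cH\cT\Gamma .
\end{equation}
Both functions are bounded by $C_M$, by Lemma \ref{crude}.

\begin{lem}\label{coer}
On $[0,T]\times\T\times\R$ we have
\begin{gather}
|\nabla\bar F|+n+|\nabla n|^2\le C_0\mu,\qquad \mu\le C_0e^{-\sigma\jc},\qquad |\nabla^2\bar F|^2\le C_Me^{-\sigma\jc}\mu,\label{mu}\\
m\ge C_0^{-1}\jc\mu,\qquad |m|+|\cT m|\le C_M\jc\mu .\label{m}
\end{gather}
\end{lem}

\begin{proof}
For large $|v|$ the function $\cF^\sharp_\ep$ decreases to $0$ as $|v|$ grows, so it is nonnegative. The cut-off $\theta$ therefore preserves the inequality in (P1).

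We use Glaeser's inequality: if $h\ge0$ on a ball $\mathcal B$ of fixed radius, then $|\nabla h|^2\le Ch\,\|h\|_{C^2(\mathcal B)}$ at its center. It follows from Taylor's formula. Applied to $n_0$, it gives $|\nabla n(0)|^2\le C_0n(0)$.

We claim that $|\nabla^2\bar F(0)|^2\le C_0e^{-\sigma\jc}\mu(0)$. This is clear for labels near $\mathcal K$, where $n_0$ is bounded below. Any other label is the center of a ball of fixed radius contained in $\Omega_+$ or in $\Omega_-$. On $\Omega_\pm$ we apply Glaeser's inequality to the two nonnegative functions $(\mp\Lambda\p_v+\p_z)(\theta\cF^\sharp_\ep)$ and $(\mp\Lambda\p_v-\p_z)(\theta\cF^\sharp_\ep)$, and the claim follows. So \eqref{mu} holds at $t=0$. The chain rule and Lemma \ref{transp}(ii) extend it to $[0,T]$.

The upper bounds in \eqref{m} follow from \eqref{alg}, \eqref{TG} and \eqref{mu}. For the lower bound, consider a trajectory with label in $\Omega_\pm$. Along it, (P1) and Lemma \ref{transp}(ii) give
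\begin{equation}\label{cone}
\mp\Gamma(t)\ge C_0^{-1}|\nabla\bar F(0)| .
\end{equation}
If $|v|$ is large enough, then $n=0$ and $\pm N\ge\jc/2$, so that $m\ge C_0^{-1}\jc\mu$.

The other labels form a compact set. Along their trajectories $n=n_0$, and $N,\Gamma,\cH\Gamma$ differ from the values of $N_0,\Gamma_0,\cH\Gamma_0$ at the label by at most $C_MT+o_{\ep\to0}(1)$. We cover this set by finitely many neighborhoods, on each of which one case of Lemma \ref{mult} holds uniformly. In case (a), $m\ge C_0^{-1}$. In cases (b) and (c), \eqref{cone} gives
\[
m=-N\Gamma-n\,\cH\Gamma\ge C_0^{-1}\big(|\nabla\bar F(0)|+n\big)=C_0^{-1}\mu .\qedhere
\]
\end{proof}

\subsubsection{Structure of the derivatives of order $s$}

The error terms will be of three kinds: weighted, more regular, or small. We therefore set
\[
\|h\|_\mu^2=\iint\frac{\jc|h|^2}{\mu}\,dz\,dc,\qquad
\|h\|_Y=\inf_{h=h_1+h_2+h_3}\Big(\|h_1\|_\mu+\|h_2\|_{1,\sigma_2}+\la^{-1/2}\|h_3\|_{0,\sigma_2}\Big),
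\]
with the convention $0/0=0$. By \eqref{mu},
\begin{equation}\label{emb}
\|h\|_{0,\sigma_1}\le C_0\|h\|_\mu,\qquad \|\psi\nabla\bar F\|_\mu\le C_0\|\psi\|_* .
\end{equation}
We work with the corrected derivative
\[
\fg=\p_z^sF-\Gamma\,\p_z^su+s\,\eta\,\p_z^{s-1}\p_c\bar F .
\]

\begin{lem}\label{good}
We have
\[
\cT\fg=-\Gamma e+r,\qquad\int\fg\,dc=\la^2\p_ze+r_0,\qquad\int(c+u)\fg\,dc=-\la^2\p_te+r_1,
\]
where $\|\fg\|_Y+\|r\|_Y\le C_M$ and $\|r_0\|_{H^1}+\|r_1\|_{L^2}\le C_M\la$. Moreover,
\begin{equation}\label{close}
\|j\|_{H^s}+\|F\|_{s,\sigma_1}\le C_0\big(1+\|\psi\|_*\big).
\end{equation}
\end{lem}

\begin{proof}
Let $\psi'=\psi-\p_z^su$. Then $\psi'(0)=0$ and
\begin{equation}\label{psip}
\cT\psi'=\p_z^sK-(c+u)\p_z^{s+1}u .
\end{equation}
This differs from $\p_z^sB_2$ by a function of $(t,z)$ whose $L^2$ norm is at most $C_M$.

Let $X=(\p_z^{s-i}\p_c^i\bar F)_{0\le i\le s}$ and $\mathbf e_0=(1,0,\dots,0)$. Define the matrix $\mathsf S$ by $(\mathsf SX)_i=(s-i)X_{i+1}$, so that $\mathsf S\mathbf e_0=0$. Differentiating $\cT\bar F=0$ produces the terms $\p^\gamma B\cdot\nabla\p^{\alpha-\gamma}\bar F$, with $|\alpha|=s$. Sorting them by $|\gamma|$, we get
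\[
\cT X+(\p_zB_2\,\mathsf S+\mathsf A')X=-\Gamma(\cT\psi')\mathbf e_0+R^1+R^2 .
\]
The terms with $|\gamma|=1$ are on the left, and the entries of $\mathsf A'$ are affine functions of $\p_zu$.

The remainder $R^1$ contains what is left of the terms with $|\gamma|\ge s-1$. It satisfies $|R^1|\le\beta(t,z)\big(|\nabla\bar F|+\jc|\nabla^2\bar F|\big)$ with $\|\beta\|_{L^2}\le C_M$. By \eqref{mu}, $\|R^1\|_\mu\le C_M$.

The remainder $R^2$ contains the terms with $2\le|\gamma|\le s-2$. There $\p^\gamma B$ is affine in $c$, with coefficients bounded in $H^1(\T)$, and $\bar F$ carries at most $s-1$ derivatives. Since $\|\bar F\|_{s-1,\sigma}\le C_0$ and $\|\bar F\|_{s,\sigma_1}\le C_M$, we get
\[
\|R^2\|_{0,\sigma}+\|R^2\|_{1,\sigma'}\le C_M\qquad(\sigma'<\sigma_1).
\]

Now set $G=(I+\eta\mathsf S)X$. All these functions are supported on trajectories which stay in $\mathcal D$. By \eqref{eta},
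\[
\cT G+\mathsf AG=-\Gamma(\cT\psi')\mathbf e_0+(I+\eta\mathsf S)(R^1+R^2),\qquad\|\mathsf A\|_{W^{1,\infty}(\mathcal D)}\le C_M .
\]
Therefore $G=-\Gamma\psi'\mathbf e_0+G^1+G^2$, where
\begin{align*}
\cT G^1+\mathsf AG^1&=\psi'\big(\cT\Gamma+\Gamma\mathsf A\big)\mathbf e_0+(I+\eta\mathsf S)R^1,& G^1(0)&=0,\\
\cT G^2+\mathsf AG^2&=(I+\eta\mathsf S)R^2,& G^2(0)&=G(0).
\end{align*}
We integrate the first equation along the flow, using $\cT\mu=0$, \eqref{TG} and \eqref{emb}. We apply Lemma \ref{transp}(i) to $G^2$ and to $(G^2,\nabla G^2)$. This gives
\[
\|G^1\|_\mu+\|G^2\|_{0,\sigma_1}\le C_0,\qquad\|\cT G^1\|_\mu+\|G^2\|_{1,\sigma_2}+\|\cT G^2\|_{1,\sigma_2}\le C_M .
\]
Denoting the first components by the index $0$, we have
\begin{equation}\label{dec}
\fg=-\Gamma\psi+G^1_0+G^2_0+\p_z^sF^r,\qquad r=-(\cT\Gamma)\psi+\cT G^1_0+\cT G^2_0+\cT\p_z^sF^r .
\end{equation}
With \eqref{estr}, this proves the bounds in $Y$.

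For the moments, we differentiate $\rho=\int F\,dc$ and $j=\int(c+u)F\,dc$, and use \eqref{mom}. We find
\begin{align*}
r_0&=-s\la\,\p_z^2\xi\;\p_z^{s-1}\!\int\bar F\,dc,\\
r_1&=-\sum_{k=1}^{s-1}\binom sk\p_z^ku\,\p_z^{s-k}\rho-\p_z^su\int F^rdc+s\int(c+u)\,\eta\,\p_z^{s-1}\p_c\bar F\,dc .
\end{align*}
The bounds on $r_0$ and $r_1$ follow from $\rho=1+\la\p_z\cE$ and \eqref{estr}.

Finally, \eqref{dec} and \eqref{emb} give $\|\fg\|_{0,\sigma_1}\le C_0(1+\|\psi\|_*)$. Since $\p_z^sj=\int(c+u)\fg\,dc-r_1$, the bound on $j$ follows from \eqref{low}. The same bound then holds for $\|u\|_{H^s}$, hence for $\|G\|_{0,\sigma_1}$ and $\|X\|_{0,\sigma_1}$. Together with Lemma \ref{crude}, this proves \eqref{close}.
\end{proof}

\subsubsection{Estimate on $\cE$ and $\psi$}

\begin{lem}\label{main}
On $[0,T]$ we have $\|\cE\|_{H^s}^2+\|\psi\|_*^2\le C_0M$.
\end{lem}

\begin{proof}
Fix $t\le T$, and let $\zeta$ solve the backward problem
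\[
\cT\zeta=e\ \text{ on }[0,t],\qquad\zeta(t)=0 .
\]

\emph{Bounds on $\zeta$.} We have $\zeta(\tau)=\psi(\tau)-\psi(t)\circ\Phi_{t,\tau}$. The weights $\mu$ and $n$ are transported, so the flow preserves $\|\cdot\|_*$ up to a factor $C_0$, by Lemma \ref{transp}(ii). Hence $\|\zeta(\tau)\|_*\le C_0M$. We claim that also
\begin{equation}\label{dual}
\Big|\iint\zeta(\tau)h\Big|\le C_0M\min\big(\|h\|_{1,\sigma},\ \la^{-1/2}\|h\|_{0,\sigma}\big).
\end{equation}
Write $\zeta(\tau)=\p_z^su(\tau)-\p_z^su(t)\circ\Phi_{t,\tau}+\zeta'(\tau)$. The first two terms are bounded by $C_0M$ in $H^0_{-\sigma}$. The function $\zeta'$ solves \eqref{psip} and vanishes at time $t$. Lemma \ref{aver}, with $\Theta$ proportional to $1$ and to $c+u$, gives $\|\zeta'\|_{0,-\sigma}\le\la^{-1/2}$. This is the second bound in \eqref{dual}. For the first one, an integration by parts gives
\[
\iint\zeta'(\tau)h=\int_\tau^t\!\!\iint\Big(\p_z^{s-1}K\,\p_zh_{\tau'}-\p_z^su\,\p_z\big((c+u)h_{\tau'}\big)\Big)d\tau',\qquad h_{\tau'}=h\circ\Phi_{\tau,\tau'} .
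\]
By \eqref{Ku} and Lemma \ref{transp}(i), this is $O(C_MT\|h\|_{1,\sigma})$. So \eqref{dual} holds.

The three bounds on $\zeta$ match the three parts of the norm of $Y$. The nonlocal part of $\cL$ is handled by $|\iint\zeta\,n\,\cH h|\le C_0\|\zeta\|_*\|h\|_{L^2}$. We conclude that
\begin{equation}\label{pair}
\Big|\iint\zeta\,\cL h\Big|+\Big|\iint\zeta\,(\cT N)h\Big|\le C_M\|h\|_Y .
\end{equation}

\emph{The energy identity.} By \eqref{alg} and Lemma \ref{good},
\begin{equation}\label{id}
\frac d{d\tau}\iint\zeta\,\cL\fg=\iint e\,(c-c_*)\fg+\iint m\,\zeta e-\iint n\,\zeta\;\p_z\!\int\fg\,dc'+\iint\zeta\big(\cL r+(\cT N)\fg\big).
\end{equation}
Call the four terms on the right $I_1,\dots,I_4$. By \eqref{pair}, $I_4=O(C_M)$. We show that the others are time derivatives, up to $O(C_M)$.

The moment relations and $\|\la e\|_{L^2}\le M$ give
\[
I_1=\int e\Big(-\la^2\p_\tau e+r_1-(u+c_*)(\la^2\p_ze+r_0)\Big)dz=-\frac12\frac d{d\tau}\|\la e\|^2_{L^2}+O(C_M),
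\]
after an integration by parts in the term containing $e\,\p_ze$. Since $e=\cT\zeta$, \eqref{m} gives
\[
I_2=\frac12\frac d{d\tau}\iint m\,\zeta^2+O(C_M).
\]
Integrating by parts in $z$, we have
\[
I_3=\la^2\iint n\,\p_z\zeta\,\p_ze+\iint\zeta\big(\p_zn\;\la^2\p_ze-n\,\p_zr_0\big).
\]
The last integral is $O(C_M)$, because $\la^2\p_ze=\p_z^s\rho$, $|\p_zn|^2\le C_0\mu$, and $n$ has bounded support. Moreover $\cT\nabla\zeta=(\p_ze,0)+O(C_M|\nabla\zeta|)$ on that support. Hence
\[
I_3=\frac{\la^2}2\frac d{d\tau}\iint n|\nabla\zeta|^2+O(C_M).
\]

We integrate \eqref{id} over $[0,t]$. As $\zeta(t)=0$, we obtain
\[
\|\la e(t)\|_{L^2}^2+\iint\big(m\,\zeta^2+\la^2n|\nabla\zeta|^2\big)\Big|_{\tau=0}=\|\la e(0)\|_{L^2}^2+2\iint\zeta\,\cL\fg\,\Big|_{\tau=0}+O(C_MT).
\]
By (H), $\|\cL\fg(0)\|_{1,\sigma}\le C_0$. So the right-hand side is at most $C_0M$, by \eqref{dual}. By \eqref{m}, the left-hand side controls $\|\cE(t)\|_{H^s}^2+\|\zeta(0)\|_*^2$, since $\cE$ has mean zero. The identity $\psi(t)\circ\Phi_{t,0}=\psi(0)-\zeta(0)$ ends the proof.
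\end{proof}

\subsection{End of the proof}

Lemma \ref{main}, \eqref{close} and \eqref{estg} give \eqref{goal}. We fix $M$ so large that $\mathcal N(0)$ and $C_0M^{1/2}$ are at most $M/2$, and we then fix $T$ and $\ep_0$. By continuity, $\mathcal N$ cannot reach $M$ before time $T$. The solution thus exists on $[0,T]$, with $\mathcal N\le M$. As $u$ is bounded in $H^s$, undoing the change of variables gives Theorem \ref{exi}. \qed

\section{Proof of Theorem \ref{con}}\label{sec-con}

We restore the index $\ep$ on the quantities of Section \ref{sec-exi}.

\subsection*{Step 1: Compactness}

By \eqref{osc}, $A_\ep$ is bounded in $H^s$ and $\p_tA_\ep$ is bounded in $H^{s-1}$. By \eqref{eqg}, $\p_tg_\ep$ is bounded in $H^{s-2}_{\sigma_2}$. The weights prevent any loss of compactness at large velocities. Along a subsequence, and uniformly on $[0,T]$, we thus have
\[
A_\ep\to A\ \text{ in }H^{s-1},\qquad g_\ep\to g\ \text{ in }H^{s-2},\qquad F_\ep\to F=\int g\,dy\ \text{ in }H^{s-1}_{\sigma_2},
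\]
for some functions $A$ and $g\in L^\infty(0,T;H^{s-1}_{\sigma_1})$. Their initial values are those of the statement.

The last term of $q_\ep$ in \eqref{mom} is $O(\ep)$ in $H^{s-2}$, so $\bar j_\ep\to\bar j_0$. With errors tending to $0$ in $H^{s-1}$,
\begin{equation}\label{uE}
\cE_\ep=\operatorname{Re}(Ae^{it/\la})+o(1),\qquad u_\ep=\operatorname{Im}(Ae^{it/\la})+o(1).
\end{equation}
From $\rho_\ep=1+\la\p_z\cE_\ep$ and $\int cF_\ep\,dc=j_\ep-u_\ep\rho_\ep$, we get $\int F\,dc=1$ and $\int cF\,dc=\bar j_0$.

\subsection*{Step 2: The corrector and the pressure}

By Step 1, with an error tending to $0$ in $H^{s-2}$,
\[
q_\ep=\p_z\Big(\int c^2F\,dc+2\bar j_0u_\ep+u_\ep^2-\tfrac12\cE_\ep^2\Big)+o(1).
\]
By \eqref{uE}, the quadratic terms contain only the time frequencies $0$ and $\pm2/\la$. Hence $e^{-it/\la}q_\ep\rightharpoonup-i\bar j_0\p_zA$, and \eqref{osc} becomes $\p_tA+\bar j_0\p_zA=0$. So $A$ is the function given in the statement.

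We also have $K_\ep-q_\ep\to0$ in $H^{s-2}$ and $u_\ep\rightharpoonup0$. Both $u_\ep^2$ and $\cE_\ep^2$ converge weakly to $|A|^2/2$, so their contributions to $K_\ep-u_\ep\p_zu_\ep$ cancel in the limit. Thus
\[
B_\ep\rightharpoonup(c,K),\qquad K=\p_z\int c^2F\,dc=:-\p_zp .
\]

\subsection*{Step 3: Passage to the limit}

For $k\ne0$, the Fourier coefficient of $\tilde\phi_\ep$ in $x$ is
\[
\big(4\pi^2|k|^2-\ep^2\p_z^2\big)^{-1}\int e^{2\pi ik\cdot(\cR_{t/\ep}(w'-w))^\perp}\,\hat g_\ep(t,k,w',z,c)\,dw'dc .
\]
The exponential is periodic in $t/\ep$, with mean $J_0(2\pi|k||w-w'|)$. As $g_\ep$ converges strongly, $\tilde\phi_\ep\to\Psi$ in the sense of distributions. The fields $a_\ep$ are bounded, so they converge weakly-$*$ to $(-\nabla_x^\perp\Psi,\nabla_w^\perp\Psi)$. Also $b_\ep\to0$. In $\cT'g_\ep=0$, these coefficients multiply derivatives of $g_\ep$, which converge strongly. Hence $g$ solves \eqref{lim}.

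\subsection*{Step 4: Uniqueness}

Let $\tilde g\in L^\infty(0,T;H^{s-1}_{\sigma_1})$ be another solution with the same datum, and $\tilde F=\int\tilde g\,dy$. The balance of mass and momentum shows that $\int c\tilde F\,dc=\bar j_0$ and that the force is $\tilde K=\p_z\int c^2\tilde F\,dc$. In this step we set
\[
\cT=\p_t+c\,\p_z+K\p_c,\qquad\Gamma=\p_cF,\qquad\delta=\tilde F-F,\qquad e=\p_z\int c^2\delta\,dc .
\]
Define $n,\mu,N,\cL,m$ as before, with this operator $\cT$, with $\bar F=F$, and with $j_0-\bar j_0$ in place of $u(0)$. The proof of Lemma \ref{coer} applies on $[0,T]$. Indeed $K$ obeys the same bound in $H^{s-1}$, and no cut-off is needed because the Jacobian of $(c,K)$ is bounded. We have
\[
\cT\delta=-\Gamma e+r,\qquad r=-e\,\p_c\delta,\qquad\int\delta\,dc=\int c\,\delta\,dc=0 .
\]
By interpolation,
\[
\|r\|_{1,\sigma_2}\le C\|\delta\|_{2,\sigma_2}^2\le C\|\delta\|_{0,\sigma_2}\|\delta\|_{4,\sigma_2}\le C\|\delta\|_{0,\sigma_2}.
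\]

Suppose that $\delta(t_0)=0$. Let $\cT\psi=e$ with $\psi(t_0)=0$, and for $t>t_0$ set
\[
d=\sup_{[t_0,t]}\Big(\|\delta\|_{0,\sigma_2}+\|(\jc\mu)^{1/2}\psi\|_{L^2}\Big).
\]
Since $\cT(\delta+\Gamma\psi)=-\psi\,\p_zF+r$, on $[t_0,t]$ we can write
\begin{equation}\label{decd}
\delta=-\Gamma\psi+\delta_1+\delta_2,\qquad\|\delta_1\|_\mu+\|\delta_2\|_{1,\sigma_2}\le C(t-t_0)\,d .
\end{equation}
For $t'\in[t_0,t]$, let $\cT\zeta=e$ with $\zeta(t')=0$. The function $e$ is the derivative of a function whose $L^2$ norm is at most $Cd$. As in the proof of Lemma \ref{main}, we get $\|(\jc\mu)^{1/2}\zeta\|_{L^2}\le Cd$ and $|\iint\zeta h|\le Cd\,\|h\|_{1,\sigma}$.

We use \eqref{id} with $\delta$ in place of $\fg$. Now $I_1=I_3=0$, so
\[
\frac d{d\tau}\iint\Big(\zeta\,\cL\delta-\tfrac12m\,\zeta^2\Big)=O(d^2).
\]
Integrating over $[t_0,t']$ gives $\iint m\,\zeta^2|_{\tau=t_0}\le C(t-t_0)d^2$. Since $\zeta(t_0)=-\psi(t')\circ\Phi_{t',t_0}$, we deduce from \eqref{m} and \eqref{decd} that $d\le C(t-t_0)^{1/2}d$. So $d=0$ on an interval whose length does not depend on $t_0$. By iteration, $\tilde F=F$ and $\tilde K=K$ on $[0,T]$.

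The difference $\tilde g-g$ then solves a transport equation with source $(a-\tilde a)\cdot\nabla_yg$, where $a$ and $\tilde a$ are the two perpendicular fields. As $J_0$ and $J_0'$ are bounded, $\|a-\tilde a\|_{L^\infty_wL^2_{x,z}}\le C\|\tilde g-g\|_{0,\sigma_2}$. Gronwall's lemma in $H^0_{\sigma_2}$ gives $\tilde g=g$.

By uniqueness, the whole family converges. Finally, by \eqref{uE}, replacing $u_\ep$ by $\operatorname{Im}(Ae^{it/\la})$ in the definition of $g_\ep$ creates an error which tends to $0$ in $L^2$ and is bounded in $H^{s-1}$. It tends to $0$ in $H^{s-2}$, and Theorem \ref{con} is proved. \qed

\section{Discussion on the sharpness of the results}\label{sec-sharp}

\subsection{On the stability condition}

Some stability assumption is needed in finite regularity. Let $\cF(v)$ be a smooth positive profile with $|\cF'|\le C\langle v\rangle\cF$, having a local minimum at which the integral in (P2) is positive. By \cite[Theorem 2.1]{HH}, for all $k$ and $l$ there are data within $\ep^l$ of $\cF$ in $W^{k,1}$ for which the solutions of \eqref{VP1} do not converge to $\cF$ on any interval $[0,T]$.

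We say that a profile is \emph{spectrally stable} if \eqref{chi} has no solution for any $k\neq0$, that is, if $\chi$ takes no negative real value in $\{\operatorname{Im}\omega>0\}$. We say that it is \emph{non-degenerate} if $\chi$ has no zero on the real axis.

\begin{prop}\label{sharp}
Let $F\in C([-T,T];H^4_\sigma)$, $\sigma>0$, solve $\p_tF+v\p_zF+K\p_vF=0$, with $\int F\,dv=1$ and $K\in C([-T,T];C^3(\T))$.
\begin{itemize}
\item[\textup{(i)}] If $F(0)$ satisfies \textup{(P)}, there is $t_1>0$ such that $F(t,z,\cdot)$ is spectrally stable for all $z$ and all $|t|\le t_1$.
\item[\textup{(ii)}] The converse holds if $F(0,z,\cdot)$ is non-degenerate for all $z$.
\end{itemize}
\end{prop}

\begin{proof}
(i) The proof of the lower bound in \eqref{m} gives $m\ge0$ for small $|t|$. The function $\mathsf N=\omega-v_*+\int n(v-\omega)^{-1}dv$ has positive imaginary part in the upper half-plane. The product $\mathsf N\chi$ tends to $0$ at infinity, and its imaginary part on the real axis is $\pi m$. By the maximum principle $\operatorname{Im}(\mathsf N\chi)\ge0$, which excludes $\chi<0$.

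(ii) We have $\omega^2\chi\to-1$ as $|\omega|\to\infty$ in the closed half-plane, uniformly in $(t,z)$. By stability and the open mapping theorem, $\chi$ omits $(-\infty,0]$ in the open half-plane. By non-degeneracy, after reducing $t_1$, it has no real zero for $|t|\le t_1$. So its principal argument extends continuously to the real axis, jointly in $(t,z,v)$. It takes values in $[-\pi,\pi]$ and tends uniformly to $\pm\pi$ as $v\to\pm\infty$.

Set $\Omega_\pm=\{\pm\arg\chi|_{t=0}>\pi/2\}$. Outside these sets, $\chi>0$ at the critical points of $F(0,z,\cdot)$. This is (P2).

Reducing $t_1$ again, we have $\pm\arg\chi\in(0,\pi]$, hence $\pm\p_vF\le0$, along all trajectories starting from $\Omega_\pm$. Let $Z_t$ be the position along the flow. As the flow preserves area,
\[
\p_vF(t)\circ\Phi_{t,0}=\p_vF(0)\,\p_zZ_t-\p_zF(0)\,\p_vZ_t .
\]
For small $t_1$, both $\p_zZ_t$ and $\p_vZ_t/t$ lie in $[1/2,2]$. Taking $t=t_1$ and $t=-t_1$, we get $|\p_zF(0)|\le\mp4t_1^{-1}\p_vF(0)$ on $\Omega_\pm$. This is (P1).
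\end{proof}

\subsection{On stability at the initial time only}

For ions, the Penrose condition is open, so it is enough to impose it at $t=0$ \cite{HR}. For electrons it does not propagate. Take a Maxwellian $\cF_0$ with density $1$ and non-constant temperature $\mathsf T(z)$. Each profile $\cF_0(z,\cdot)$ is spectrally stable and non-degenerate. But $|\p_z\cF_0|/|\p_v\cF_0|$ grows like $|v|$ wherever $\mathsf T'\ne0$, so (P1) fails. By Proposition \ref{sharp}, any solution as above with this datum has unstable profiles at times arbitrarily close to $0$.

\section{Conclusion}

The finite Larmor radius approximation for electrons holds at the kinetic level and in Sobolev regularity, with the plasma oscillations as correctors. Its stability is decided by the parallel profile alone. Among non-degenerate profiles, condition (P) selects exactly those which are spectrally stable on a time interval around $0$.

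Three limitations remain. The result is local in time. It requires smoothness and exponential decay in the parallel velocity, so it does not cover the exactly monokinetic data of \cite{HK}. Finally, Proposition \ref{sharp} concerns linear stability: we have not proved that the nonlinear limit fails for every datum violating (P).

\end{document}
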